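\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title[Envelopes and Ricci-flat metrics on K3 surfaces]{Sharp regularity of plurisubharmonic envelopes and an exact formula for Ricci-flat K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the plurisubharmonic envelope of a nef class on a K3 surface lies in $W^{1,2}$ if and only if a series of Brjuno type, indexed by the integral classes of square $-2$, converges. The proof rests on an exact formula, valid for every Ricci-flat metric on a K3 surface, which expresses the Green energy of the square of a harmonic form in terms of the periods.
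\end{abstract}
\maketitle

\section{Introduction}

Plurisubharmonic envelopes are quite regular in cohomology classes of positive volume. In a K\"ahler class the envelope of a smooth function is $C^{1,1}$, by Chu--Zhou \cite{CZ} and Tosatti \cite{To1}. The same holds on a Zariski open set for big line bundles \cite{Be} and for nef and big classes \cite{CTW}, and Laplacian bounds are known in all big classes \cite{BD,DT}. These results need a K\"ahler current. In a nef class of volume zero there is none, and the envelope may have a pole along a divisor \cite{DPS}.

On Calabi--Yau manifolds, Tosatti conjectured that the envelope of every nef class is bounded \cite[Conjecture 4.1]{To2}. On K3 surfaces this was proved for big classes and for rational classes \cite{FT1}, and for the eigenclasses of automorphisms of positive entropy \cite{Ca}. It was also proved for real divisor classes on projective K3 surfaces of Picard rank at least three without $(-2)$-curves \cite{FT2}. Uniqueness of the positive current in such classes is studied in \cite{SSV,FO}. We show that the regularity of the envelope is a problem of small divisors, and we solve this problem completely at the level of $W^{1,2}$.

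Let $X$ be a K3 surface with a Ricci-flat K\"ahler form $\omega$ and a holomorphic $2$-form $\Omega$, normalized by $\int\omega^2=1$ and $\int\Omega\wedge\overline\Omega=2$. Put $\kappa=[\omega]$ and $dd^c=2\sqrt{-1}\partial\overline\partial$. For a nef class $\alpha\in H^{1,1}(X,\R)$, with harmonic representative $\theta_\alpha$, the envelope is
\[
V_\alpha=\sup\{v\in PSH(X,\theta_\alpha)\ |\ v\le0\}.
\]
Changing the obstacle or the representative changes the envelope by a bounded function, which does not affect the properties studied here. If $\alpha$ is K\"ahler, $\vp_\alpha$ denotes the function of mean zero such that $\theta_\alpha+dd^c\vp_\alpha$ is Ricci-flat.

A \emph{root} is a class $\delta\in H^2(X,\Z)$ with $\delta^2=-2$, of any Hodge type. Define
\begin{equation}\label{B}
B_1(\alpha)=\sum|\alpha\cdot\delta|\log^+\frac1{|\delta\cdot\Omega|},\qquad
B_2(\alpha)=\sum(\alpha\cdot\delta)^2(\kappa\cdot\delta)\log^+\frac1{|\delta\cdot\Omega|},
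\end{equation}
where both sums run over the roots with $\alpha\cdot\delta<0<\kappa\cdot\delta$. Such a root has $\delta\cdot\Omega\ne0$, since otherwise it would be effective and $\alpha$ would not be nef.

\begin{theorem}\label{main}
For every nef class $\alpha$ on a K3 surface, the following are equivalent.
\begin{enumerate}[(1)]
\item $V_\alpha\in W^{1,2}(X)$.
\item The Ricci-flat potentials $\vp_{\alpha+\ve\kappa}$ are bounded in $W^{1,2}(X)$ as $\ve\to0$.
\item $B_2(\alpha)<\infty$.
\end{enumerate}
If $B_1(\alpha)<\infty$, then $\vp_{\alpha+\ve\kappa}$ converges uniformly, so $\alpha$ contains a closed positive current with continuous potentials.
\end{theorem}

Every quasi-plurisubharmonic function is in $W^{1,p}$ for $p<2$, and the bounded ones are in $W^{1,2}$. On a surface, $W^{1,2}$ is exactly the domain of definition of the Monge--Amp\`ere operator \cite{Bl}. We will see that there are projective K3 surfaces on which $B_2(\alpha)=\infty$ for almost every $\alpha$ in the boundary of the K\"ahler cone, and these classes violate the conjecture above.

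For boundedness of $V_\alpha$, the theorem gives the necessary condition $B_2<\infty$ and the sufficient condition $B_1<\infty$. The terms of the two series differ by the factor $|\alpha\cdot\delta|(\kappa\cdot\delta)$, which is bounded above. We do not know whether $B_1<\infty$ is also necessary.

Theorem \ref{main} follows from an estimate with exact constants, uniform up to the boundary of the K\"ahler cone. It is analogous to Yoccoz's estimate of the size of Siegel discs by the Brjuno function \cite{Yo}.

\begin{theorem}\label{estimate}
There is a constant $C=C(X,\kappa)$ such that every K\"ahler class $\alpha$ with $\alpha\cdot\kappa=1$ satisfies
\[
\left|\int_Xd\vp_\alpha\wedge d^c\vp_\alpha\wedge\omega-\frac{B_2(\alpha)}{2\pi}\right|\le C,
\qquad \osc\vp_\alpha\le\frac{B_1(\alpha)}{2\pi}+C.
\]
\end{theorem}

The source of this estimate is an identity. Let $P\subset H^2(X,\R)$ be the positive $3$-plane spanned by $\kappa$, $\mathrm{Re}\,\Omega$ and $\mathrm{Im}\,\Omega$. Let $\delta_P$ be the orthogonal projection of $\delta$ to $P$. Let $G$ be the Green function of $-\Delta$ with mean zero.

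\begin{theorem}\label{formula}
For every Ricci-flat K\"ahler metric on a K3 surface, normalized as above, and every harmonic anti-self-dual $2$-form $h$ whose class $\eta$ has $\eta^2=-1$,
\begin{equation}\label{exact}
\iint_{X\times X}G(x,y)\,h^2(x)\,h^2(y)=\frac1{24\pi}\sum_{\delta^2=-2}\frac{\big(|\delta\cdot\eta|-|\delta_P|\big)_+^4}{|\delta_P|}.
\end{equation}
Moreover, the function $\psi(x)=\int_XG(x,y)h^2(y)$ satisfies
\begin{equation}\label{sup}
\osc\psi\le\frac1{8\pi}\sum_{\delta^2=-2}\frac{\big(|\delta\cdot\eta|-|\delta_P|\big)_+^2}{|\delta_P|}.
\end{equation}
\end{theorem}

Series expansions of K3 metrics have been developed near degenerate limits \cite{KTZ,FXY}. In contrast, \eqref{exact} is a closed formula on the whole moduli space, including all collapsing regions. Together with Lemma \ref{potential}, it computes the Dirichlet energy of every Ricci-flat potential $\vp_\alpha$ from the periods. It also shows that the series in \eqref{exact} is the restriction of a quartic polynomial in $\eta$, as happens for Zagier's sums of positive parts of quadratic forms \cite{Za}.

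The idea of the proof is to vary the metric in three directions at once. The positive $3$-planes in $P\oplus\R\eta$ form a hyperbolic $3$-space. On it, the left side of \eqref{exact} is an eigenfunction of the Laplacian and $\osc\psi$ is a subsolution, with poles where a root vanishes. For a dense set of choices this space has a compact arithmetic quotient, so the maximum principle applies with no analysis of collapsing metrics.

Differential equations of this kind were obtained from supersymmetry by Lin, Shao, Wang and Yin \cite{LSWY} for the four-point couplings of the K3 sigma model. Following \cite{KOP}, they express these couplings as theta lifts by means of string duality. We do not use their results. The construction of currents from potentials at successive scales follows \cite{Ca,FT2}.

Section 2 contains the proof of Theorem \ref{formula}. Theorems \ref{estimate} and \ref{main} are proved in Section 3, and examples are given in Section 4.

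\section{The a priori estimate}

Let $\Lambda$ be the K3 lattice. A \emph{pair} $(P,\eta)$ consists of a positive definite $3$-plane $P\subset\Lambda_\R$ and a vector $\eta\in P^\perp$ with $\eta^2=-1$. Its Hodge norm is given by $\|v\|^2=v_P^2-(v-v_P)^2$. A root satisfies $\|\delta\|^2=2|\delta_P|^2+2$, so locally in $P$ only finitely many roots have bounded $\delta_P$. The pair is \emph{regular} if $P^\perp$ contains no root.

We use the following consequence of Yau's theorem, the Torelli theorem and the surjectivity of the period map \cite[12.K]{Bes}, \cite{Hu}. For regular $P$ there is a marked K3 manifold $M$ with a hyperk\"ahler metric $g$ whose K\"ahler forms $\omega_1,\omega_2,\omega_3$ represent an orthonormal basis of $P$. It is unique up to isometries preserving the marking up to sign, and locally it depends smoothly on $P$.

Write $\mu=\omega_i^2=2\,d\mathrm{vol}$ and $d^c_if=-df\circ I_i$, where $I_i$ is the complex structure of $\omega_i$. Then $\omega_i\wedge dd^c_if=\frac12\Delta f\,\mu$. If $h$ is the harmonic representative of $\eta$, then $h^2=-H\mu$ with $H\ge0$ and $\int H\mu=1$. The function $\psi$ of Theorem \ref{formula} is determined by
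\[
\Delta\psi=2(H-1),\qquad\int\psi\,\mu=0.
\]
The left sides of \eqref{exact} and \eqref{sup} are
\[
E=-\int\psi H\mu=\frac12\int|\nabla\psi|^2\mu,\qquad F=\osc\psi.
\]
These are continuous functions of the regular pair, even in $\eta$ and invariant under $O(\Lambda)$.

\subsection{The variation of the metric}
Fix $i$, and put
\begin{equation}\label{geodesic}
\kappa_t=\cosh t\,[\omega_i]+\sinh t\,\eta,\qquad\eta_t=\dot\kappa_t.
\end{equation}
As long as $\kappa_t$ is K\"ahler on $(M,I_i)$, let $\omega(t)\in\kappa_t$ be the K\"ahler form with $\omega(t)^2=\mu$. Together with the other two forms $\omega_j$, it defines the hyperk\"ahler metric of a plane $P_t$. The form $\dot\omega$ is closed, primitive and of type $(1,1)$, so it is the harmonic representative $h(t)$ of $\eta_t$. The form $\dot h-\omega$ is $dd^c$-exact, and $\omega\wedge\dot h=-h^2$. Hence
\begin{equation}\label{ode}
\dot\omega=h,\qquad\dot h=\omega+dd^c\psi,
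\end{equation}
where $\psi=\psi_i(t)$ is the function attached to $(P_t,\eta_t)$. Write $E_i(t)=E(P_t,\eta_t)$.

\begin{proposition}\label{identity}
At $t=0$ we have
\[
\sum_{i=1}^3\ddot\psi_i=3\psi+3|\nabla\psi|^2-6E,\qquad\sum_{i=1}^3\ddot E_i=15E.
\]
\end{proposition}

\begin{proof}
Differentiating $\omega\wedge dd^c\psi=-h^2-\mu$ twice with \eqref{ode}, we get
\begin{align}
\omega\wedge dd^c\dot\psi&=-3h\wedge dd^c\psi,\label{first}\\
\omega\wedge dd^c\ddot\psi&=-4h\wedge dd^c\dot\psi-3\omega\wedge dd^c\psi-3(dd^c\psi)^2.\label{second}
\end{align}
At $t=0$ consider the $1$-forms $\beta=\sum_id^c_i\dot\psi_i$ and $\gamma=\iota_{\nabla\psi}h$. Both are coclosed, because $\omega_i$ and $h$ are coclosed. Since $dd^c_i\dot\psi_i$ has type $(1,1)$ for $I_i$, \eqref{first} gives
\[
\omega_j\wedge d\beta=\omega_j\wedge dd^c_j\dot\psi_j=-3h\wedge dd^c_j\psi.
\]
Contracting $\omega_j\wedge h=0$ with $\nabla\psi$ and applying $d$ gives $\omega_j\wedge d\gamma=-h\wedge dd^c_j\psi$. Thus $d(\beta-3\gamma)$ is exact and anti-self-dual, hence zero. As $b_1(M)=0$, we obtain $\beta=3\gamma$. Since $h\wedge\gamma=\frac12\iota_{\nabla\psi}h^2$, it follows that
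\begin{equation}\label{key}
\sum_ih\wedge dd^c_i\dot\psi_i=-\frac32\dv(H\nabla\psi)\,\mu.
\end{equation}
We also have
\begin{equation}\label{algebra}
\sum_i(dd^c_i\psi)^2=\big((\Delta\psi)^2-|\nabla^2\psi|^2\big)\mu.
\end{equation}
Indeed, both sides are $SO(4)$-invariant quadratic forms in $\nabla^2\psi$, and they agree for the functions $x_1^2$ and $|x|^2$ on $\R^4$.

Now sum \eqref{second} over $i$. Using $H=1+\frac12\Delta\psi$ and the Bochner formula, we find
\begin{align*}
\frac12\Delta\sum_i\ddot\psi_i&=6\dv(H\nabla\psi)-\frac92\Delta\psi-3(\Delta\psi)^2+3|\nabla^2\psi|^2\\
&=\frac32\Delta\psi+3\langle\nabla\Delta\psi,\nabla\psi\rangle+3|\nabla^2\psi|^2
=\frac32\Delta\big(\psi+|\nabla\psi|^2\big).
\end{align*}
Each $\ddot\psi_i$ has mean zero, so the first identity follows.

Next, $E=-\int\psi\,\omega\wedge dd^c\psi$. By \eqref{first}, $\dot E=5\int\psi\,h\wedge dd^c\psi$, and so
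\[
\frac15\ddot E=-E+\int\psi(dd^c\psi)^2+2\int\psi\,h\wedge dd^c\dot\psi.
\]
The right side of \eqref{algebra} is $\dv(\Delta\psi\nabla\psi-\frac12\nabla|\nabla\psi|^2)\mu$. Summing over $i$ and using \eqref{key}, we obtain
\[
\frac15\sum_i\ddot E_i=-3E-\frac32\int\Delta\psi|\nabla\psi|^2\mu+3\int H|\nabla\psi|^2\mu=3E.\qedhere
\]
\end{proof}

\subsection{The poles}
The next proof uses the standard bubbling analysis of Einstein $4$-manifolds \cite{An,BKN}.

\begin{proposition}\label{pole}
Let regular pairs $(P_j,\eta_j)$ converge to $(P,\eta)$, and suppose that $\pm\delta$ are the only roots in $P^\perp$. Put $\rho_j=|\delta_{P_j}|$. Then
\[
\rho_jF(P_j,\eta_j)\to\frac{(\delta\cdot\eta)^2}{4\pi},\qquad\rho_jE(P_j,\eta_j)\to\frac{(\delta\cdot\eta)^4}{12\pi}.
\]
\end{proposition}

\begin{proof}
We may pass to subsequences freely. We first bound the diameters. Along a path of regular planes, \eqref{ode} shows that the metrics can be chosen with $\mu$ fixed and $\|\dot g\|_{L^2}\le C|\dot P|$. The mean distance $\iint d(x,y)\mu(x)\mu(y)$ is comparable to the diameter, by volume comparison. By the segment inequality \cite{CC}, its derivative is at most $C\,\mathrm{diam}\,\|\dot g\|_{L^1}$. Hence its logarithm is Lipschitz along such paths. The non-regular planes form a locally finite union of submanifolds of codimension three, so the diameters of the $g_j$ are bounded. Therefore the $g_j$ are uniformly non-collapsed, and $|G_j(x,y)|\le Cd(x,y)^{-2}$ by \cite{LY}.

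Let $s_j=(\max|Rm(g_j)|)^{-1/2}$, with the maximum attained at $o_j$. For the complex structure with K\"ahler class $\delta_{P_j}/\rho_j$, the class $\delta$ is effective and has area $\rho_j\to0$. The monotonicity formula then forces $s_j\to0$.

With any choice of base points, $s_j^{-2}g_j$ subconverges smoothly to a complete hyperk\"ahler manifold $Y$ with Euclidean volume growth and $\int|Rm|^2<\infty$. By \cite{BKN,Kr}, $Y$ is $\R^4$ or an ALE space whose second homology is a root lattice of type ADE. A root of this lattice gives a root of $\Lambda$ whose projection to $P_j$ is $O(s_j^2)$, and so it gives $\pm\delta$ for large $j$. Thus $Y$ is $\R^4$ or the Eguchi--Hanson space.

With base points $o_j$ the limit is not flat. So $\rho_j/s_j^2$ tends to the area of its exceptional sphere, and we may rescale by $\rho_j^{-1}$ instead. The limit at $o_j$ is then the Eguchi--Hanson space $Y_0$ with a sphere of area one. At points whose rescaled distance from $o_j$ tends to infinity the limit is $\R^4$, because two disjoint spheres cannot both represent $\pm\delta$.

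On $Y_0$ the square of the usual radial coordinate, divided by its minimum, is a function $\sigma\ge1$. The measure $\mu$ pushes forward to $\sigma\,d\sigma$, and
\[
\Delta f(\sigma)=\frac{4\pi}\sigma\big((\sigma^2-1)f'\big)'.
\]
The space of $L^2$ harmonic $2$-forms is one-dimensional \cite{Hi}, and the form with period one has $H=\sigma^{-4}$. The solution of $\Delta f=2\sigma^{-4}$ vanishing at infinity is $f=-1/(4\pi\sigma)$.

The $L^2$ norm of $2$-forms is scale invariant. Hence $h_j$ converges locally smoothly to an $L^2$ harmonic form in each rescaled limit. This form is zero on $\R^4$, and it has period $\pm\delta\cdot\eta$ on $Y_0$. In the inequality
\[
\rho_j|\psi_j(x)|\le C\int\frac{\rho_j}{d(x,y)^2}\,(H_j\mu_j)(y),
\]
the points at rescaled distance more than $K$ from $x$ contribute at most $CK^{-2}$. It follows that $\rho_j\psi_j$ is uniformly bounded, and that it tends to zero along points whose rescaled distance from $o_j$ tends to infinity. By elliptic regularity and the maximum principle, it converges on $Y_0$ to $-(\delta\cdot\eta)^2/(4\pi\sigma)$. This gives the first limit. Since $H_j\mu_j$ has mass one, we also get
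\[
\rho_jE\to(\delta\cdot\eta)^4\int_1^\infty\frac{\sigma^{-3}\,d\sigma}{4\pi\sigma}=\frac{(\delta\cdot\eta)^4}{12\pi}.\qedhere
\]
\end{proof}

\subsection{Convergence of the series}
For a pair $(P,\eta)$, let $W=P\oplus\R\eta$, a space of signature $(3,1)$. Write $v=v_W+v_\perp$ with $v_\perp\in W^\perp$, and let $\nu(P)=\#\{v\in\Lambda:\|v\|\le1\}$.

\begin{lemma}\label{count}
Let $c=1/50$. There is an absolute constant $C$ such that, for every pair and every $N\ge2$, at most $C\nu(P)N^{3-c}$ roots satisfy $\|\delta_\perp\|\le2$ and $\|\delta\|\le N$.
\end{lemma}

\begin{proof}
Let $\mathcal S$ be this set of roots, and put $\nu=\nu(P)$. A ball of bounded radius contains $O(\nu)$ lattice points. For $\delta\in\mathcal S$ we have $|\delta_W^2|\le2$, so $\delta_W$ is at bounded distance from the light cone $\{(ru,\pm r):u\in S^2\}$ of $W$.

By a \emph{slab} we mean a set $\{x:|x_W\cdot e-c_0|\le C\}$, where $e\in W$, $\|e\|=1$ and $c_0\in\R$. The part of the cone with $r\le CN$ meets a slab in a set of volume $O(N^2)$. Indeed, if $|e_P|\ge1/4$, then for each $r$ the direction $u$ lies in a zone of area $O(1/r)$. Otherwise, for each $u$ the radius $r$ lies in an interval of bounded length. Hence a slab contains $O(\nu N^2)$ elements of $\mathcal S$.

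Suppose first that some $v\in\Lambda\setminus\{0\}$ has $\ell=\|v\|\le N^{-c}$. Then $|v^2|<1$, so $v^2=0$ and $\|v_W\|\ge\ell/\sqrt2$. For $\delta\in\mathcal S$ we have $\delta_W\cdot v_W=\delta\cdot v+O(\ell)$, and $\delta\cdot v$ is an integer of size at most $N\ell$. So $\mathcal S$ is covered by $O(1+N\ell)$ slabs, and the claim follows.

Otherwise we use Jarn\'\i k's argument with differences. Cover $\mathcal S$ by $O(N^{3-3c})$ balls of radius $N^c$. Call $\delta\in\mathcal S$ \emph{paired} if $\delta+v\in\mathcal S$ for some $v$ with $\|v\|\le2N^c$ and $\|v_W\|\ge1$. A ball containing an unpaired element contains only $O(\nu)$ elements of $\mathcal S$. There are $O(N^{44c})$ possible vectors $v$. For each of them, the equation $2\delta\cdot v=-v^2$ confines $\delta$ to a slab. Hence $\#\mathcal S\le C\nu(N^{3-3c}+N^{2+44c})$.
\end{proof}

For $k=2,4$ put
\[
f_{k,\delta}=\frac{(|\delta\cdot\eta|-|\delta_P|)_+^k}{|\delta_P|},\qquad\Phi_k=\sum_{\delta^2=-2}f_{k,\delta}.
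\]
We have $(\delta\cdot\eta)^2-|\delta_P|^2=2-\|\delta_\perp\|^2$. So $f_{k,\delta}=0$ unless $\|\delta_\perp\|^2<2$, and $f_{k,\delta}\le C\|\delta\|^{-k-1}$ when $\|\delta\|\ge2$. By Lemma \ref{count}, $\Phi_k$ converges locally uniformly in $(P,\eta)$ after removing finitely many terms. In particular it is continuous on regular pairs.

\subsection{The maximum principle}
\begin{proof}[Proof of Theorem \ref{formula}]
Let $w$ be one of the three functions
\[
F-\frac{\Phi_2}{8\pi},\qquad\pm\Big(E-\frac{\Phi_4}{24\pi}\Big).
\]
We must show that $w\le0$.

Let $W\subset\Lambda_\R$ have signature $(3,1)$, with no root in $W^\perp$. The pairs contained in $W$, up to the sign of $\eta$, form a hyperbolic $3$-space $\Hy_W$ of curvature $-1$. The curves \eqref{geodesic} for $i=1,2,3$ are orthogonal geodesics of unit speed in it. The non-regular points form a discrete set, and we call them \emph{poles}.

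If $\delta_W^2\ge0$, then $f_{k,\delta}=0$ on $\Hy_W$. If $\delta_W^2=-m^2<0$, let $r$ be the distance to the pole $\eta=\delta_W/m$. Then $|\delta\cdot\eta|=m\cosh r$ and $|\delta_P|=m\sinh r$, so
\[
f_{k,\delta}=m^{k-1}\frac{e^{-kr}}{\sinh r}.
\]
It follows that $\Delta_\Hy\Phi_k=(k^2-1)\Phi_k$ away from the poles.

By Proposition \ref{identity}, $\Delta_\Hy E=15E$. At a regular point, let $x_+$ and $x_-$ be a maximum point and a minimum point of $\psi$. Along the $i$-th geodesic we have $F\ge\psi_i(t)(x_+)-\psi_i(t)(x_-)$, with equality at $t=0$. Since $\nabla\psi(x_\pm)=0$, the second derivatives of these three functions add up to $3F$. Thus in all three cases, for smooth $\phi$,
\begin{equation}\label{viscosity}
\Delta_\Hy\phi\ge3w\quad\text{at each regular local maximum of $w-\phi$ where $w>0$.}
\end{equation}

We claim that if $B=B_r(p)\subset\Hy_W$ has no pole on its boundary, then
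\begin{equation}\label{ball}
w(q)\le\frac{\cosh d(p,q)}{\cosh r}\max_{\partial B}w_+\quad\text{for all regular }q\in B.
\end{equation}
Suppose first that each pole comes from a single pair of roots $\pm\delta$. By Proposition \ref{pole}, $w=o(1/d(\cdot,p_l))$ near each pole $p_l\in B$. Let $\phi$ be the right side of \eqref{ball} plus
\[
\ve\sum_l\frac{e^{-2d(q,p_l)}}{\sinh d(q,p_l)}.
\]
Then $\phi\ge0$, $\Delta_\Hy\phi=3\phi$, and $w-\phi\to-\infty$ at the poles. By \eqref{viscosity}, $w-\phi$ has no positive maximum. Letting $\ve\to0$ gives \eqref{ball}.

The assumption on the poles holds if any two independent roots have independent projections to $W$. This excludes only countably many proper algebraic subsets of the Grassmannian. So a general $W$ is a limit of spaces for which \eqref{ball} holds, and the claim follows from the continuity of $w$ on regular pairs.

Now suppose that $W$ is defined over $\mathbb Q$ and contains no nonzero rational isotropic vector. Its stabilizer in $O(\Lambda)$ acts cocompactly on $\Hy_W$, by the compactness criterion for arithmetic groups \cite{BH}. The function $w_+$ is invariant, and by \eqref{ball} it is bounded near each pole. Hence it is bounded. Taking $q=p$ and letting $r\to\infty$ in \eqref{ball}, we get $w\le0$ on $\Hy_W$.

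Finally, such spaces $W$ are dense. The space $\Lambda_{\mathbb Q}\cong\langle1\rangle^3\oplus\langle-1\rangle^{19}$ contains the anisotropic form $\langle1,1,1,-7\rangle$. The group $O(\Lambda_{\mathbb Q})$ is dense in $O(\Lambda_\R)$, which acts transitively on subspaces of signature $(3,1)$. By continuity, $w\le0$ at every regular pair.
\end{proof}

\section{Regularity of envelope}

We now fix $(X,\omega,\Omega)$, its plane $P$ and its Hodge norm. The constants $C$, and those implied by $O(\cdot)$, depend only on these data. A nef class with $\alpha\cdot\kappa=1$ can be written as
\[
\alpha=\kappa+s\eta,\qquad0\le s\le1,
\]
where $(P,\eta)$ is a pair. We follow the geodesic \eqref{geodesic} with $\omega_i=\omega$, and write $\psi_t,E_t,F_t$ for the quantities attached to $(P_t,\eta_t)$. Put
\[
\chi_s(t)=(s\cosh t-\sinh t)_+,\qquad\cE(v)=\int_Xdv\wedge d^cv\wedge\omega.
\]

\begin{lemma}\label{potential}
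If $\alpha$ is K\"ahler and $s=\tanh T$, then
\[
\vp_\alpha=\int_0^T\chi_s(t)\,\psi_t\,dt,\qquad\cE(\vp_\alpha)=3\int_0^T\chi_s(t)^2\sinh t\,E_t\,dt.
\]
\end{lemma}

\begin{proof}
For $\beta$ in the span of $\kappa$ and $\eta$, the harmonic representative at time $t$ is
\[
\Pi_t\beta=(\beta\cdot\kappa_t)\,\omega(t)-(\beta\cdot\eta_t)\,h(t).
\]
By \eqref{ode}, $\Pi_t\beta=\theta_\beta+dd^cu_\beta(t)$, where $u_\beta(t)=-\int_0^t(\beta\cdot\eta_{t'})\psi_{t'}\,dt'$. Now $\Pi_T\alpha=\omega(T)/\cosh T$ is Ricci-flat, and $-\alpha\cdot\eta_t=\chi_s(t)$ on $[0,T]$. This proves the first formula.

For the second, consider
\[
J(t)=\int u_\alpha(\theta_\alpha+\Pi_t\alpha)\wedge\omega+\int u_\kappa(\Pi_t\alpha)^2.
\]
We have $J(0)=0$. The potentials have mean zero, and both $\theta_\alpha\wedge\omega$ and $(\Pi_T\alpha)^2$ are constant multiples of $\mu$. Hence $J(T)=-\cE(\vp_\alpha)$. Integration by parts gives
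\[
\dot J=2\int\dot u_\alpha\,\Pi_t\alpha\wedge\Pi_t\kappa+\int\dot u_\kappa(\Pi_t\alpha)^2.
\]
Since $\int\psi_t\,\Pi_t\beta\wedge\Pi_t\beta'=(\beta\cdot\eta_t)(\beta'\cdot\eta_t)E_t$, this equals $-3(\alpha\cdot\eta_t)^2(\kappa\cdot\eta_t)E_t$. Finally, $\kappa\cdot\eta_t=\sinh t$.
\end{proof}

\subsection{Roots near a geodesic}
Let $\xi=\kappa+\eta$ and $\xi'=\kappa-\eta$ be the isotropic endpoints of the geodesic. For a root $\delta$ put
\[
a=-\delta\cdot\xi,\qquad b=\delta\cdot\xi',\qquad z=|\delta\cdot\Omega|.
\]
Then
\begin{equation}\label{coordinates}
\delta=\frac b2\xi-\frac a2\xi'+O(z)+\delta_\perp,\qquad ab=z^2+2-\|\delta_\perp\|^2.
\end{equation}
Let $\cA$ be the set of roots with $0<a<b$ and $\|\delta_\perp\|\le2$. The next estimate needs no Diophantine condition on $\xi$.

\begin{proposition}\label{regular}
We have $\displaystyle\sum_{\delta\in\cA}\frac a{(1+ab)^2}\le C$, uniformly in $\eta$.
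\end{proposition}

\begin{proof}
The roots in $\cA$ with $b<1$ have bounded norm, so we may discard them. For powers of two $R,N\ge1$, let $\cA(R,N)$ be the set of $\delta\in\cA$ with $R\le b<2R$ and $N^2\le1+ab<4N^2$. Put
\[
S(R,N)=N^{-4}\sum_{\delta\in\cA(R,N)}a.
\]
On $\cA(R,N)$ we have $N\le3R$, $a\le4N^2/R$, and $a,z=O(N)$.

Choose $t$ with $e^t=R/N$. In the Hodge norm of $P_t$, the elements of $\cA(R,N)$ have size $O(N)$. The unit ball of this norm lies in a bounded neighborhood of a segment of length $O(e^t)$, so $\nu(P_t)=O(R/N)$. Lemma \ref{count} now gives
\begin{equation}\label{saving}
\#\cA(R,N)\le CRN^{2-c},\qquad S(R,N)\le CN^{-c}.
\end{equation}

We claim that, for fixed $N$ and $\ve>0$,
\begin{equation}\label{scales}
\#\{R:S(R,N)\ge\ve\}\le C\log Q,\qquad Q=2+N/\ve.
\end{equation}
Integrating \eqref{scales} over $0<\ve<CN^{-c}$ gives $\sum_RS(R,N)\le CN^{-c}\log(2N)$. Summing over $N$ then proves the proposition.

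To prove \eqref{scales}, let $S(R,N)\ge\ve$ and $R\ge Q^{C_0}$, with $C_0$ large. We will find a rational isotropic subspace $U$, with an integral Pl\"ucker vector $\pi_U\ne0$, such that
\begin{equation}\label{subspace}
\|\pi_U\|\le Q^C,\qquad Q^{-C}R^{-1}\le\dist(\xi,U)\le Q^CR^{-1}.
\end{equation}

By \eqref{saving}, the set $\cA'$ of elements of $\cA(R,N)$ with $a\ge Q^{-C}R^{-1}$ has at least $Q^{-C}R$ elements. It lies in the convex body
\[
\cB=\{y\xi+x:|y|\le R,\ \|x\|\le CN\},
\]
which we may assume contains a basis of $\Lambda$. By the theorems of Minkowski and Mahler \cite[Section 3.5]{TV}, there are a basis $v_1,\dots,v_{22}$ of $\Lambda$ and numbers $L_i\ge1$ such that
\[
L_iv_i\in C\cB,\qquad\cB\cap\Lambda\subset\Big\{\sum x_iv_i:|x_i|\le L_i\Big\},\qquad\prod L_i\le CRN^{21}.
\]
Let $I=\{i:L_i\ge Q^{C_1}\}$, and let $U$ be spanned by the $v_i$ with $i\in I$. Counting the points of the box gives $\prod_{i\in I}L_i\ge Q^{-C}R$, where $C$ depends on $C_1$. So $I\ne\emptyset$ if $C_0$ is large in terms of $C_1$.

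Consider a coset of $U$ on which the quadratic polynomial $x^2+2$ is not identically zero. By the Schwartz--Zippel lemma, the polynomial vanishes on at most a fraction $2Q^{-C_1}$ of the points of the box in this coset. All such cosets together contain at most $CRN^{21}Q^{-C_1}$ elements of $\cA'$, which is less than $\#\cA'$ for large $C_1$. Hence there is $\delta\in\cA'$ with $(\delta+u)^2=-2$ for all $u\in U$. This means that $U$ is isotropic and $\delta\perp U$.

Put $\pi_U=\bigwedge_{i\in I}v_i$. From $L_iv_i\in C\cB$ we get $\|\pi_U\|\le Q^C$ and $\|\xi\wedge\pi_U\|\le Q^C/R$. So $d=\dist(\xi,U)\le Q^C/R$. Write $\xi=u+e$ with $u\in U$ and $\|e\|=d$. As $\xi$ and $u$ are isotropic, $2\xi\cdot e=e^2$. By \eqref{coordinates},
\[
Q^{-C}R^{-1}\le a=|\delta\cdot e|\le C(Rd^2+Nd)\le Q^Cd.
\]
This proves \eqref{subspace}.

Suppose now that there are five such values $R_1<\dots<R_5$ with $R_{i+1}\ge Q^{C_2}R_i$, and let $U_i$ be their subspaces. The space $U_i'=U_i\cap\dots\cap U_5$ is the kernel of the map $x\mapsto(x\wedge\pi_{U_j})_{j\ge i}$. This map has an integer matrix with entries at most $Q^C$, so its nonzero singular values are at least $Q^{-C}$. Therefore
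\[
Q^{-C}R_i^{-1}\le\dist(\xi,U_i')\le Q^CR_i^{-1}.
\]
For large $C_2$ this gives $U_1'\subsetneq\dots\subsetneq U_5'$. That is impossible, because isotropic subspaces have dimension at most three. This proves \eqref{scales}.
\end{proof}

\subsection{Proofs of the main results}
\begin{proof}[Proof of Theorem \ref{estimate}]
Put $q_2=\chi_s$ and $q_4=\chi_s^2\sinh t$. On $[0,\infty)$ these functions are Lipschitz and vanish for $t\ge T$, and they satisfy $0\le q_k\le e^{-t}$ and $|q_k'|\le Ce^{-t}$. Let
\[
I_{k,\delta}=\int_0^Tq_k(t)f_{k,\delta}(P_t,\eta_t)\,dt.
\]
Only the roots with $m^2:=ab-z^2>0$ contribute. We write $\sum'$ for the sum over those with $a,b>0$, which picks one root from each pair $\pm\delta$. By Theorem \ref{formula} and Lemma \ref{potential},
\begin{equation}\label{sums}
\int_0^T\chi_sF_t\,dt\le\frac1{4\pi}{\sum}'I_{2,\delta},\qquad\cE(\vp_\alpha)=\frac1{4\pi}{\sum}'I_{4,\delta}.
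\end{equation}
Put $n=\sqrt{ab}$ and $\tau=\frac12\log(b/a)$, so that $a=ne^{-\tau}$ and $m\le\min(n,\sqrt2)$. Along the geodesic,
\[
x:=|\delta_{P_t}|=\sqrt{z^2+n^2\sinh^2(t-\tau)},\qquad y:=|\delta\cdot\eta_t|=n\cosh(t-\tau),
\]
and $f_{k,\delta}=m^{2k}x^{-1}(x+y)^{-k}$. We distinguish three cases.

\emph{Case 1: $\tau\le0$.} Here $f_{k,\delta}$ decreases for $t\ge0$. These roots contribute at most $\Phi_k(P,\eta)\le C$ in total.

In the other two cases $\tau>0$, so $\delta\in\cA$.

\emph{Case 2: $\tau>0$ and $z\ge n/2$.} Here $x\ge y/2$, so
\[
I_{k,\delta}\le Cm^{2k}n^{-k-1}\int_\R\frac{e^{-t}\,dt}{\cosh^3(t-\tau)}\le Cam^{2k}n^{-k-2}\le\frac{Ca}{(1+ab)^2}.
\]

\emph{Case 3: $\tau>0$ and $z<n/2$.} Here $n^2\le8/3$ and $z<1$. The range $|t-\tau|\ge1$ contributes $O(a)$, as in Case 2. For $|t-\tau|\le1$ we have $(y-x)^k=n^k+O(n^{k-1}x)$ and $n|t-\tau|\le x$. Hence
\[
q_k(t)f_{k,\delta}=q_k(\tau)\frac{n^k}x+O(a).
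\]
If $z=0$, then $\tau>T$, because $\kappa_t$ is K\"ahler on $[0,T]$. So $q_k(\tau)=0$ and $I_{k,\delta}=O(a)$. If $z>0$, integration gives
\begin{equation}\label{log}
I_{k,\delta}=2n^{k-1}q_k(\tau)\log\frac nz+O(a).
\end{equation}
For $\tau<1$ the interval of integration is cut off at $t=0$. But then $\delta$ lies in a fixed finite set, so $\log(n/z)=O(1)$ and \eqref{log} still holds.

Since $\delta\cdot\kappa_t=n\sinh(\tau-t)$, we have
\[
nq_2(\tau)=(\alpha\cdot\delta)_-\le a,\qquad n^3q_4(\tau)=(\alpha\cdot\delta)_-^2(\kappa\cdot\delta)\le an^2.
\]
For $k=4$, replacing $\log(n/z)$ by $\log(1/z)$ in \eqref{log} costs $O(an^2|\log n|)=O(a)$. For $k=2$, the same replacement gives an upper bound up to $O(a)$.

It remains to compare with \eqref{B}. A root giving a nonzero term of $B_2(\alpha)$ has $0<a<b$ and $z<1$. By \eqref{coordinates}, it lies in $\cA$ and has $ab\le3$. If it is not in Case 3, then $z\ge n/2$, and its term is at most $an^2\log(2/n)=O(a)$. By Proposition \ref{regular}, the sum of all the errors is bounded. Thus \eqref{sums} gives $\cE(\vp_\alpha)=B_2(\alpha)/2\pi+O(1)$ and
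\begin{equation}\label{absolute}
\int_0^T\chi_sF_t\,dt\le\frac{B_1(\alpha)}{2\pi}+C.
\end{equation}
By Lemma \ref{potential}, the left side of \eqref{absolute} bounds $\osc\vp_\alpha$.
\end{proof}

We need two known facts. The first is the estimate of \cite{FGS,GPTW}, see also \cite[Section 4.2]{To2}: for nef $\alpha$,
\begin{equation}\label{GPTW}
\sup_X|\vp_{\alpha+\ve\kappa}-V_{\alpha+\ve\kappa}|\le C(X,\kappa,\alpha),\qquad0<\ve\le1.
\end{equation}
The second is that any two $A\omega$-plurisubharmonic functions $v\le v'$ satisfy
\begin{equation}\label{monotone}
\cE(v')\le\cE(v)+2A\int(v'-v)\,\omega^2.
\end{equation}
For smooth functions, \eqref{monotone} follows from $\cE(v')-\cE(v)=-\int(v'-v)\,dd^c(v+v')\wedge\omega$. This uses only a lower bound for the Laplacians, so the general case follows by applying the heat semigroup.

\begin{proof}[Proof of Theorem \ref{main}]
The result is trivial if $\alpha$ is a multiple of $\kappa$. By scaling, we may assume that $\alpha=\kappa+s_0\eta$ with $0<s_0\le1$. For $0<s<s_0$, the class $\alpha_s=\kappa+s\eta$ is K\"ahler and equals $(s/s_0)(\alpha+\ve\kappa)$, where $\ve=s_0/s-1$. If $\kappa\cdot\delta>0$, then $(\alpha_s\cdot\delta)_-$ is nondecreasing in $s$. Hence $B_i(\alpha_s)$ increases to $B_i(\alpha)$ as $s\to s_0$. By Theorem \ref{estimate}, (2) and (3) are equivalent.

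If (2) holds, a weak limit $u$ of the potentials is $\theta_\alpha$-plurisubharmonic and lies in $W^{1,2}$. Since $V_\alpha\ge u-\sup u$, \eqref{monotone} gives (1). Conversely, $V_{\alpha+\ve\kappa}\ge V_\alpha$, so \eqref{GPTW} gives $\vp_{\alpha+\ve\kappa}\ge V_\alpha-C$. Then (1) implies (2), again by \eqref{monotone}.

Finally, let $B_1(\alpha)<\infty$. By \eqref{absolute} and monotone convergence, $\chi_{s_0}F_t$ is integrable on $\{\tanh t<s_0\}$. We have $|\psi_t|\le F_t$, and $\chi_s$ increases to $\chi_{s_0}$. By Lemma \ref{potential} and dominated convergence, $\vp_{\alpha_s}$ converges uniformly. The limit is a continuous $\theta_\alpha$-plurisubharmonic function.
\end{proof}

\section{Examples}

\subsection{Examples of complex dimension two}
Let $\mathcal P$ be the manifold of orthonormal triples $(\mathrm{Re}\,\Omega,\mathrm{Im}\,\Omega,\kappa)$ in $\Lambda_\R$. Over each point lies the sphere $S^{18}$ of unit vectors $\eta\in P^\perp$, with its probability measure. We put $\alpha=\kappa+\eta$. If $\Omega^\perp$ contains no root, the K\"ahler cone of the corresponding K3 surface is the positive cone. The sphere then parametrizes all rays in its boundary.

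\begin{proposition}\label{examples}
\begin{enumerate}[(1)]
\item For almost every point of $\mathcal P$ and almost every $\eta$, we have $B_1(\alpha)<\infty$.
\item For a dense $G_\delta$ set of points of $\mathcal P$, we have $V_\alpha\notin W^{1,2}$ for almost every $\eta$. The same holds in the submanifold $\{\Omega\cdot L=0\}$, for any primitive $L\in\Lambda$ with $L^2>0$. In particular there are projective examples of every degree.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Restrict to a compact subset of $\mathcal P$, and fix a root of large norm $R$. The distribution of $\delta\cdot\Omega\in\mathbb C$ has density $O(R^{-2})$ on the unit disc. By \eqref{coordinates}, $\delta$ contributes to $B_1$ only if $\|\delta_\perp\|\le2$. This confines $\eta$ to a set of measure $O(R^{-18})$, and on that set the contribution is $O(R^{-1})\log^+(1/z)$. So its integral is $O(R^{-21})$. There are $O(R^{20+\ve})$ roots of norm at most $R$, by the divisor bound applied to a hyperbolic plane in $\Lambda$. Hence $B_1$ is locally integrable.

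(2) Define $B_2\in[0,\infty]$ by \eqref{B} at all points, whether or not $\alpha$ is nef. It is lower semicontinuous. By Fatou's lemma, the set $\mathcal O_K\subset\mathcal P$ where $\{\eta:B_2>K\}$ has measure greater than $1-1/K$ is open.

Suppose that the plane spanned by $\mathrm{Re}\,\Omega$ and $\mathrm{Im}\,\Omega$ is rational. Then $\Lambda'=\Lambda\cap\Omega^\perp$ has signature $(1,19)$. It contains a hyperbolic plane \cite[Chapter 14]{Hu}, and hence a root. The group $O(\Lambda')$ is a lattice in $O(1,19)$ and permutes the walls $\delta^\perp$ with $\delta\in\Lambda'$. By ergodicity of the geodesic flow, almost every geodesic crosses these walls at arbitrarily late times and at angles bounded below. This property depends only on the forward endpoint, so it holds for almost every ray from $\kappa$. Thus for almost every $\eta$ there is a root with $\delta\cdot\Omega=0$ and $\alpha\cdot\delta<0<\kappa\cdot\delta$, and so $B_2=\infty$.

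Rational planes are dense, also inside $L^\perp$. Therefore $\bigcap_{K\in\mathbb N}\mathcal O_K$ is a dense $G_\delta$ set in both cases. We intersect it with the dense $G_\delta$ set where $\Lambda\cap\Omega^\perp$ is $0$, respectively $\Z L$. There every $\alpha$ is nef, and Theorem \ref{main} applies.
\end{proof}

\subsection{Examples of higher dimensions}
Let $Y$ be any compact Calabi--Yau manifold, and let $p:X\times Y\to X$ be the projection. Restricting to the slices $X\times\{y\}$, as in \cite[Section 4]{CZ}, shows that the envelope of $p^*\theta_\alpha$ is $p^*V_\alpha$. Thus in every dimension at least two there are projective Calabi--Yau manifolds with nef classes whose envelopes are not in $W^{1,2}$. For envelopes in nef classes on Calabi--Yau manifolds, the range $p<2$ of $W^{1,p}$ regularity is therefore optimal.

\end{document}
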